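\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\title[$2$-torsion in class groups of orders defined by binary forms]{The mean number of $2$-torsion elements in the class groups of orders defined by binary forms}
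\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every degree $N\ge3$ and every signature $(r_1,r_2)$, we find the average size of $\Cl(R_f)[2]$, where $R_f$ is the order defined by an irreducible integral binary $N$-ic form $f$ and the forms are ordered by height. For odd $N$ the average is $1+2^{1-r_1-r_2}\zeta(2)/\zeta(N+1)$; the case $N=3$ is a theorem of Swaminathan. For even $N$ it is the sum of a genus-theoretic term and two Euler products. The results are unconditional, and $f$ need not be primitive. We also find the corresponding averages for narrow class groups and ideal groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
An irreducible integral binary form $f$ of degree $N$ defines an order $R_f$ in a number field of degree $N$, and every cubic order is of this kind. Swaminathan \cite{Sw} proved that the average size of $\Cl(R_f)[2]$ over cubic forms is $1+\frac14\zeta(2)/\zeta(4)$ in the totally real case and $1+\frac12\zeta(2)/\zeta(4)$ in the complex case. For primitive forms of odd degree $N>3$ he showed that the average is bounded, but left unevaluated the $p$-adic integrals that determine it. He also raised the question of even degree. We determine the average in all degrees.

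Fix $N\ge3$ and a signature $(r_1,r_2)$ with $r_1+2r_2=N$, and put $n=\lfloor N/2\rfloor$. Let $U_N$ be the space of binary $N$-ic forms, and let $\mathrm H(f)$ be the largest absolute value of a coefficient of $f$. An \emph{average} is the limit, as $X\to\infty$, of the mean over irreducible $f\in U_N(\Z)$ with $r_1$ real roots and $\mathrm H(f)<X$. Class groups are groups of classes of invertible ideals. For a prime $p$, write
\[
\pi_j=1+p+\dots+p^j,\qquad s_p=p^{-2}+p^{-4}+\dots+p^{-2n},
\]
and for even $N$ let
\[
\kappa_N=\prod_p\Big(1+s_p+\frac{p^n-s_p}{\pi_N}\Big).
\]

\begin{theorem}\label{main}
The average size of $\Cl(R_f)[2]$ is
\begin{itemize}
\item[(a)] $\displaystyle 1+2^{1-r_1-r_2}\,\frac{\zeta(2)}{\zeta(N+1)}$ if $N$ is odd;
\medskip
\item[(b)] $\displaystyle \sum_D|D|^{-n}+2^{1-r_1-r_2}\Big(\frac{\zeta(n)}{\zeta(N)}+\kappa_N\Big)$ if $N$ is even.
\end{itemize}
Here $D$ runs through the fundamental discriminants, including $1$, subject to $D>0$ when $r_1>0$.
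\end{theorem}

The same proof applies to the narrow class group $\Cl^+(R_f)$, and it gives the mean $2$-torsion in the group $\mathcal I(R_f)$ of invertible fractional ideals.

\begin{theorem}\label{narrow}
Suppose $r_1>0$. The average size of $\Cl^+(R_f)[2]$ is $1+2^{-r_2}\zeta(2)/\zeta(N+1)$ if $N$ is odd. If $N$ is even, it is
\[
\sum_D|D|^{-n}+2^{1-n}\frac{\zeta(n)}{\zeta(N)}+2^{-r_2}\kappa_N,
\]
where $D$ runs through the fundamental discriminants of both signs, including $1$.
\end{theorem}

\begin{theorem}\label{ideals}
The average size of $\mathcal I(R_f)[2]$ is $\zeta(2)/\zeta(N+1)$ if $N$ is odd, and $\prod_p(1+s_p-s_p/\pi_N)$ if $N$ is even.
\end{theorem}

For $N>3$, the family considered in \cite{Sw} is that of primitive forms. Its averages are as follows.

\begin{theorem}\label{primitive}
Put $\alpha_0=\sum_{j=0}^n\pi_{N-2j}$. Over primitive forms, the average size of $\Cl(R_f)[2]$ is $1+2^{1-r_1-r_2}\prod_p(\alpha_0/\pi_N)$ if $N$ is odd. If $N$ is even, then with $D$ as in Theorem~\ref{main} it is
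\[
\sum_D|D|^{-n}\prod_{p\mid D}\frac{p^n\pi_n}{\pi_N}+2^{1-r_1-r_2}\Big(\prod_p\Big(1+\frac{\pi_n}{\pi_N}\Big)+\prod_p\frac{\alpha_0+p^n}{\pi_N}\Big).
\]
\end{theorem}

\begin{remark}
For $N\ge4$, not every order is defined by a binary form. We make no claim about the family of all orders of degree $N$ ordered by discriminant.
\end{remark}

As in \cite{BV,HSV,Sw}, we count classes of pairs $(I,\delta)$ with $I^2=\delta R_f$, separating them into reducible and irreducible classes. There are two main new steps.

The first concerns the reducible classes, whose number is a product of local factors. We average these factors in the completed local rings of the surface $\PP^1_{\Z_p}$, rather than in a space of matrices as in \cite{Sw}. A nontrivial $2$-torsion ideal determines a complete intersection ideal $J$ of such a ring with $f\in J^2$. The sum over $J$ is governed by the mean absolute value of a resultant. Its generating series is not rational, but the product of these series over all closed points of $\PP^1_{\F_p}$ is $1/(1-T)$; see Lemmas~\ref{resultant} and~\ref{conductor}.

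The second is an asymptotic count of irreducible classes in even degree (Theorem~\ref{irr}). These correspond to orbits of orthogonal groups on rational symmetric matrices with cyclic denominator. We prove a bound in the cusp that loses no factor of $X^\varepsilon$ or $\log X$, and a geometric sieve that isolates the invertible ideals.

\subsection{Historical context and related work}
Bhargava \cite{Bh} found the mean $2$-torsion in the class groups of cubic fields. Bhargava and Varma found the mean $3$-torsion for quadratic orders \cite{BV3}, and showed that $\#\Cl[2]-2^{1-r_1-r_2}\#\mathcal I[2]$ has mean $1$ over cubic orders \cite{BV}. Using a parametrization of Wood \cite{Wo2}, Ho, Shankar and Varma proved the following extension, which we use.

\begin{theorem}[{\cite[Theorem 6(a)]{HSV}}]\label{hsv}
For odd $N\ge3$, the average of $\#\Cl(R_f)[2]-2^{1-r_1-r_2}\#\mathcal I(R_f)[2]$ over primitive forms is $1$.
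\end{theorem}

The case $N=3$ of Theorem~\ref{ideals} is the main step in \cite{Sw}. We follow that paper in controlling the reducible classes at large primes by the work of Bhargava, Shankar and Wang \cite{BSW}.

In even degree, Siad \cite{Si} treated monic forms, and Swaminathan \cite{Sw2} treated forms with any fixed leading coefficient. For maximal orders they obtain upper bounds, which are equalities under a conjectural tail estimate. Sums over genera of unimodular forms, and terms reflecting genus theory, occur in both papers. Our parametrization in even degree is that of \cite{Sw2} by square roots of the inverse different, written with rational matrices. Bhargava, Shankar and Swaminathan \cite{BSS} let the leading coefficient vary when $N=4$, in order to bound Selmer averages. The idea of using equidistribution of matrices of rank one modulo the leading coefficient is theirs. Conditionally sharp upper bounds for fields defined by even-degree forms of bounded height are announced in \cite{Sw2}.

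Our sieve follows Browning and Heath-Brown \cite{BHB} in covering a sparse set by lattices. Generating functions for the factorization of random $p$-adic polynomials appear in \cite{BCFG}, and computing expected numbers of roots by a change of variables goes back to Evans \cite{Ev} in the $p$-adic setting.

\section{Algebraic preliminaries}

Implied constants may depend on $N$. We write $\ee(x)=e^{2\pi ix}$ and $\Z_\infty=\R$, and a bar denotes reduction modulo $p$. Probabilities $\Pr$ and means $\E$ refer to Haar measure.

\subsection{Orders and square classes}
Let $f=\sum f_ix^{N-i}y^i$ be a form over $\Z$ or $\Z_v$ with $f_0\ne0$ and discriminant $\Delta(f)\ne0$. Let $K_f$ be the algebra over the fraction field generated by a root $\theta$ of $f(x,1)$. The order $R_f\subset K_f$ has the basis consisting of $1$ and the elements $f_0\theta^k+\dots+f_{k-1}\theta$ for $0<k<N$. Its discriminant is $\Delta(f)$, and its isomorphism class is unchanged by $\GL_2$ and by $f\mapsto-f$. Clearly $R_{cg}=\Z+cR_g$.

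If $g$ is primitive, then $\operatorname{Spec}R_g$ is the subscheme $g=0$ of $\PP^1$. The ideal $I_g=R_g+R_g\theta$ is invertible, $I_g/R_g\cong\Z/g_0\Z$, and the inverse different is $g'(\theta)^{-1}I_g^{N-2}$, where $g'$ is the derivative of $g(x,1)$. For these facts see \cite{Wo1} and \cite[\S2.1]{HSV}; they hold equally over $\Z_p$. Over $\Z_p$, a form near $f$ has a root near $\theta$ in $K_f$ and defines the same order. The local quantities introduced below are therefore locally constant where $\Delta\ne0$.

For an order $R$ of rank $N$ over $\Z_p$, the group $R^\times$ has a subgroup of finite index isomorphic to $\Z_p^N$. Hence
\begin{equation}\label{herbrand}
\#(R^\times/R^{\times2})=|2|_p^{-N}\,\#R^\times[2]\le4^N.
\end{equation}
For $f\in U_N(\Z_p)$ and $e\in\{0,1\}$, let $\iota_p^e(f)$ be the number of invertible ideals with square $p^eR_f$. This is the number of cosets $uR_f^\times$ with $u^2\in p^eR_f^\times$, so \eqref{herbrand} gives
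\begin{equation}\label{roots}
\iota_p^e(f)=|2|_p^{-N}\,\E_{\delta\in R_f^\times}\#\{u\in K_f:u^2=p^e\delta\}\le4^N.
\end{equation}
Taking norms shows that $\iota_p^1=0$ for odd $N$. If $p^2\nmid\Delta(f)$, then $R_f$ is maximal and not all ramification indices are even, so $\iota_p^0(f)=1$ and $\iota_p^1(f)=0$.

Now let $f\in U_N(\Z)$ be irreducible. Let $\cS(R_f)$ be the group of pairs $(I,\delta)$ with $I$ invertible and $I^2=\delta R_f$, modulo the pairs $(\kappa R_f,\kappa^2)$. Let $\cS^+(R_f)$ be the subgroup on which $\delta$ is totally positive. A class is \emph{reducible} if $\delta\in\Q^\times K_f^{\times2}$, and \emph{irreducible} otherwise. Dividing $\delta$ by the square of a local generator of $I$ gives a square class $\delta_v$ of units of $R_f\otimes\Z_v$.

\begin{lemma}\label{selmer}
We have $\#\cS(R_f)=2^{r_1+r_2}\#\Cl(R_f)[2]$ and $\#\cS^+(R_f)=2^{r_2}\#\Cl^+(R_f)[2]$. The number of reducible classes is at most $2\prod_p(\iota_p^0(f)+\iota_p^1(f))$. If $K_f$ has no quadratic subfield, equality holds, and for $r_1>0$ half of these classes lie in $\cS^+(R_f)$.
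\end{lemma}

\begin{proof}
Let $U=R_f^\times$, with totally positive subgroup $U^+$. The map $\cS\to\Cl[2]$ is onto, and its kernel $U/U^2$ has order $2^{r_1+r_2}$. Its restriction to $\cS^+$ has kernel $U^+/U^2$ and the same image as $\Cl^+[2]\to\Cl[2]$, whose kernel has order $2^{r_1}/[U:U^+]$. This gives the first two formulas. A reducible class has a representative $(I,d)$ with $d$ a squarefree integer, and this is unique if $K_f$ has no quadratic subfield. Such a pair is specified by the sign of $d$ and the localizations of $I$.
\end{proof}

We reduce imprimitive forms to primitive ones by means of weights. Fix $c\ge1$. For primitive $g\in U_N(\Z_p)$ and $\delta\in R_g^\times$, put
\[
w_p(\delta)=\#\{u\in R_g^\times/R_{cg}^\times:\delta\in u^2R_{cg}^\times\}.
\]

\begin{lemma}\label{content}
For primitive irreducible $g\in U_N(\Z)$, the fibre of $\cS(R_{cg})\to\cS(R_g)$ over $(I,\delta)$ has $\prod_{p\mid c}w_p(\delta_p)$ elements. Over $\Z_p$ we have $w_p\le4^N$, and every function $\Phi$ on $R_g^\times/R_g^{\times2}$ satisfies
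\[
\E_{\delta\in R_g^\times}\,w_p(\delta)\Phi(\delta)=\E_{\delta\in R_{cg}^\times}\,\Phi(\delta).
\]
\end{lemma}

\begin{proof}
The fibre is the set of invertible $R_{cg}$-ideals $I'$ with $I'R_g=I$ and $I'^2=\delta R_{cg}$, and $w_p$ counts the possible localizations of $I'$. A nonzero value of $w_p$ is the order of the $2$-torsion of the finite group $R_g^\times/R_{cg}^\times$, which is at most $\#(R_g^\times/R_g^{\times2})$. For the last formula, sum over $u$ and substitute $u^2\delta$ for $\delta$.
\end{proof}

\subsection{A parametrization in even degree}\label{sec-param}
Let $N=2n$, and let $V$ be the space of symmetric $N\times N$ matrices. Working over $\Z$ or $\Z_v$, consider pairs $(A,B)$ of symmetric matrices in which $A$ is integral and unimodular, $B$ has entries in the fraction field, and $T=A^{-1}B$ has separable characteristic polynomial. Let $g$ be a primitive form proportional to $\det(x-yT)$; over $\Z$ we take $g_0>0$. Let $\theta\in K_g$ act by $T$. We call the pair \emph{projective} if the standard lattice is an invertible $R_g$-module. This is a local condition.

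For $q\ge1$, define
\[
Y_q=\{\lambda uu^t/q:\lambda\in(\Z/q)^\times,\ u\in(\Z/q)^N\text{ primitive}\}+V(\Z),
\]
and let $Y_{q,p}$ be its closure in $V(\Q_p)$, which depends only on $|q|_p$. The set $Y_q$ consists of the $B\in V(\Q)$ for which $(\Z^N+B\Z^N)/\Z^N$ is cyclic of order $q$. It is a union of $q^N\prod_{p\mid q}(1-p^{-N})$ cosets of $V(\Z)$.

\begin{prop}[cf.\ \cite{Sw2}]\label{param}
For primitive irreducible $g$ with $g_0>0$, the $\GL_N(\Z)$-orbits of projective pairs with form $g$ are in bijection with $\cS(R_g)$, and every such pair has $B\in Y_{g_0}$. Over $\Z_v$ the orbits are in bijection with $R_g^\times/R_g^{\times2}$. In each case the stabilizer is $R_g^\times[2]$.
\end{prop}

\begin{proof}
To $(I,\delta)$ attach the lattice $L=I\cdot I_g^{n-1}$ with the forms
\[
A(v,w)=\Tr\frac{vw}{\delta g'(\theta)},\qquad B(v,w)=\Tr\frac{\theta vw}{\delta g'(\theta)}.
\]
For invertible $I$, the form $A$ is unimodular exactly when $L^2/(\delta g'(\theta))$ is the inverse different, that is, when $I^2=\delta R_g$. Conversely, $T$ makes $\Q^N$ a free $K_g$-module of rank one, and every nondegenerate form for which $T$ is self-adjoint has the displayed shape. Changing the generator of this module replaces $(I,\delta)$ by $(\kappa I,\kappa^2\delta)$. This gives the bijection and the stabilizer, and the argument over $\Z_v$ is identical. Finally, $(L+\theta L)/L$ is locally isomorphic to $I_g/R_g$, so $B\in Y_{g_0}$.
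\end{proof}

We call a projective pair over $\Z$ \emph{irreducible} if both $g$ and its class are irreducible. Over $\Z_v$, the form $A$ attached to a unit $\delta$ is isomorphic to
\[
A_{g,\delta}(v,w)=\Tr(\delta vw/g'(\theta))\qquad(v,w\in I_g^{n-1}).
\]
The span of $1,\theta,\dots,\theta^{n-1}$ is isotropic for $A_{g,1}$. Thus, if $d(A)$ denotes the square class of $(-1)^n\det A$, then $d(A_{g,\delta})$ is the class of the norm of $\delta$.

\begin{lemma}\label{projective}
Let $p>N$, and let the columns of $C$ be a basis of $\{v\in\Z_p^N:Bv\in\Z_p^N\}$. Suppose that the pencil $(xA-yB)C$ has nonzero determinant modulo $p$ and has no member of corank at least $2$ over $\overline\F_p$. Then $(A,B)$ is projective over $\Z_p$.
\end{lemma}

\begin{proof}
We may take $g=\det((xA-yB)C)$. Choose $k\in\Z$ with $g(k,1)$ a unit. Then $R_g=\Z_p[(k-\theta)^{-1}]$, and $T'=(k-T)^{-1}=C((kA-B)C)^{-1}A$ is integral. The pencil is equivalent to the one spanned by $1$ and $T'$, so $T'$ has a cyclic vector modulo $p$. By Nakayama's lemma, $\Z_p^N\cong R_g$.
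\end{proof}

\section{Asymptotic formulae for reducible and irreducible classes}

\subsection{Reducible classes}

\begin{prop}\label{red}
Let $\iota_p=\iota_p^0$ for all $p$, or $\iota_p=\iota_p^0+\iota_p^1$ for all $p$. The average of $\prod_p\iota_p(f)$ is $\prod_p\E_{f\in U_N(\Z_p)}\iota_p(f)$, and any set of forms of density zero contributes nothing to it. The analogous statement holds for primitive forms.
\end{prop}

\begin{proof}
Let $m(f)$ be the product of the primes whose squares divide $\Delta(f)$. By \eqref{roots}, $\prod_p\iota_p(f)\ll_\varepsilon m(f)^\varepsilon$. By \cite[Theorem 5]{BSW}, there is $\vartheta>0$ such that only $O(X^{N+1-\vartheta})$ forms of height less than $X$ have $m(f)>X^{1/2}$. (Either the strongly or the weakly dividing part of $m(f)$, in the terminology of that paper, exceeds $X^{1/4}$.) These forms contribute $o(X^{N+1})$.

The condition $p^2\mid\Delta$ has density $O(p^{-2})$. Counting in residue classes modulo $m^2\le X$, we see that forms with $M<m(f)\le X^{1/2}$ contribute $O(X^{N+1}M^{-1/2})$. For all other forms the product equals $\prod_{p\le M}\iota_p(f)$. This truncated product never exceeds the full one, and it is bounded and locally constant outside a closed null set. Its average is therefore the product of its local means. Both assertions follow on letting $M\to\infty$. For primitive forms, note also that the forms divisible by a prime $p>M$ have density $O(1/M)$.
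\end{proof}

\subsection{Irreducible classes}
Let $\Sigma\subset\{\pm1\}^{r_1}$ be either the whole group or the trivial subgroup. For even $N$, define independent random unimodular forms $A_v$ as follows. At a prime $p$, choose $f\in U_N(\Z_p)$ and then $\delta\in R_f^\times$ at random, write $f=p^kg$ with $g$ primitive, and put $A_p=A_{g,\delta}$. At infinity, put $A_\infty=A_{g,\delta}$, where $g$ has $r_1$ real roots and the sign vector of $\delta$ is random in $\Sigma$.

\begin{theorem}\label{irr}
The average number of irreducible classes in $\cS(R_f)$ with sign vector in $\Sigma$ is $2^{r_2}\#\Sigma\cdot\Theta$. Here $\Theta=1$ for odd $N$, and for even $N$
\[
\Theta=2\sum_{\mathcal G}\prod_{v\le\infty}2\Pr(A_v\cong\mathcal G\otimes\Z_v),
\]
the sum being over the genera of unimodular integral symmetric bilinear forms of rank $N$. The same holds for primitive forms, with each $A_p$ conditioned on $k=0$.
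\end{theorem}

We treat even $N$ first. Fix $c\ge1$ and consider the forms $f=cg$ with $g$ primitive. We shall count over the regions
\begin{equation}\label{cone}
0<g_0\le X,\qquad g(x,1)/g_0\in\mathcal P,
\end{equation}
where $\mathcal P$ is a bounded Jordan measurable set of separable monic real polynomials with $r_1$ real roots, and show that the count is asymptotic to a constant times the volume $\Vol(\mathcal P)X^{N+1}/(N+1)$. By additivity and monotonicity, the same then holds for dilates of Jordan measurable subsets of these regions. This suffices, since $\max_{0\le k\le N}|g(1,k)|\gg\mathrm H(g)$ shows that finitely many images of such regions under $\pm\GL_2(\Z)$ cover the relevant forms of height less than $1$.

Fix a unimodular $A\in V(\Z)$, and let $G=\SO(A)$ act on $V$ by conjugating $T=A^{-1}B$. We write $G(\Z_p)$ for $G(\Q_p)\cap\SL_N(\Z_p)$. Let $\phi_p(B)=w_p(\delta_p)$ if $(A,B)$ is projective over $\Z_p$, let $\phi_p(B)=0$ otherwise, and put $\phi=\prod_p\phi_p$. Until we sum over $c$, implied constants may depend on $A$, $c$ and $\mathcal P$.

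\subsubsection{Change of variables}
Let $P$ be the characteristic polynomial of $T$. There is an invariant volume form $d\gamma$ on $G$, defined over $\Q$, such that for each place $v$
\begin{equation}\label{jac}
\int_{V(\Q_v)}\Phi(B)\,dB=\int\sum_{[B]}\frac1{\#\mathrm{Stab}(B)}\int_{G(\Z_v)}\Phi(\gamma B)\,d\gamma\,dP,
\end{equation}
where $[B]$ runs over the $G(\Z_v)$-orbits above $P$; compare \cite[Proposition 3.10]{BS}. Indeed, the geometric fibre over a separable $P$ is one orbit with finite stabilizer. The ratio of $dB/dP$ to a fixed invariant form on $G$ is thus a unit on the space of separable $P$, hence a constant times a power of the discriminant. It is homogeneous of degree $0$ because $\dim V=1+2+\dots+N$, so it is constant.

The orthogonal group of $A$ over $\Z_v$ contains a reflection. The sum of $1/\#\mathrm{Stab}$ over the $G(\Z_v)$-orbits in one projective orbit of that group is therefore $2/\#R_g^\times[2]$. We substitute $g(x,1)=qP$ in \eqref{jac} and apply Proposition~\ref{param}, Lemma~\ref{content} and \eqref{herbrand}. This gives
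\begin{equation}\label{beta}
\begin{split}
\beta_p&:=\int_{\Z_p}|q|_p^N\int_{Y_{q,p}}\phi_p(B)\,dB\,dq\\
&\phantom{:}=|2|_p^{-N}\Vol(G(\Z_p))\int_{g\text{ primitive}}2\Pr_{\delta\in R_{cg}^\times}(A_{g,\delta}\cong A)\,dg.
\end{split}
\end{equation}

\subsubsection{Counting in a bounded region}

\begin{lemma}\label{body}
For a compactly supported Riemann integrable function $\psi$ on $V(\R)$,
\[
\lim_{X\to\infty}\frac{N+1}{X^{N+1}}\sum_{q\le X}\ \sum_{B\in Y_q\ \mathrm{irreducible}}\phi(B)\psi(B)=\int\psi\,dB\cdot\prod_p\beta_p.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: finitely many primes.} The lattice dual to $V(\Z)$ consists of the integral quadratic forms $Q$, with $\langle Q,uu^t\rangle=Q(u)$. For $Q\ne0$, Weyl differencing gives
\begin{equation}\label{gauss}
\big|\E_{u\in(\Z/q)^N}\,\ee(\lambda Q(u)/q)\big|\ll\big(|Q|\gcd(\lambda,q)/q\big)^{1/2}.
\end{equation}
By M\"obius inversion, the mean over primitive $u$ is $O_Q(q^{-1/2})$ when $\lambda$ is a unit. Hence $Y_q/V(\Z)$ equidistributes in $V(\R)/V(\Z)$ as $q\to\infty$.

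Fix a large $M$, and write $q=q_1q_2$, with $q_1$ the part supported on primes $p\le M$. If $m$ is supported on these primes, the elements of $Y_q$ in a given class of $\prod_{p\le M}Y_{q,p}$ modulo $m$ form a translate of $mY_{q_2}$. So for fixed $q_1$, the set $Y_q$ equidistributes in $V(\R)\times\prod_{p\le M}Y_{q,p}$. Each $q$ contributes $O(q^N)$, and the density of the $q$ with $q_1>M'$ tends to $0$ as $M'\to\infty$. Summing over $q$, we obtain the asserted limit up to $O(1/M)$, provided that $\phi$ and $\prod\beta_p$ are truncated to $p\le M$ and irreducibility is ignored.

\emph{Step 2: large primes.} We show that only $O(X^{N+1}/M)+o(X^{N+1})$ matrices $B\in\bigcup_{q\le X}Y_q$ in a fixed ball fail the criterion of Lemma~\ref{projective} at some $p>M$. Cover $Y_q$ by the lattices $L_u=V(\Z)+\Z uu^t/q$ for $u\in\PP^{N-1}(\Z/q)$. There are at most $q^N/\varphi(q)$ of them, and each has $O(q)$ points in the ball.

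The dual of $L_u$ is $\{Q:q\mid Q(u)\}$. Averaging \eqref{gauss} over all $\lambda$ modulo $q$ shows that a given $Q\ne0$ lies in this dual for a proportion $O(|Q|^{1/2}q^{-1/3})$ of the $u$. Thus, for a small fixed $\vartheta>0$, all but a proportion $O(q^{-1/4})$ of the duals have no nonzero vector shorter than $q^\vartheta$. We discard the exceptions. By transference, the ball lies in a box with sides $\gg q^\vartheta$ and volume $O(q)$ in the coordinates given by a reduced basis of $L_u$.

Suppose $p\nmid q$, so that we may take $C=1$. Symmetric matrices of corank at least $2$ have codimension $3$. Hence the $B$ for which some $xA-B$ has such corank form a subvariety of codimension at least $2$. For large $p$, failure therefore implies $F_1(B)\equiv F_2(B)\equiv0\pmod p$, for two fixed coprime polynomials $F_1,F_2$. The primes $M<p\le q^\vartheta$ account for $O(q/M)$ points of the box. For larger primes we use \cite[Lemma 2.1]{BHB}: in a box of volume $W$ with sides at least $Y$, two coprime integral polynomials of bounded degree and height at most $H$ have a common prime factor exceeding $Y$ at $O(W\log(WH)/Y)$ points. Our change of coordinates is invertible over $\Z[1/q]$ and has height $q^{O(1)}$. So these primes account for $O(q^{1-\vartheta}\log q)$ points.

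Suppose $p\mid q$. For $B\in L_u\cap Y_q$ the matrix $C$ depends only on $u$, and $B\mapsto BC$ is an integral linear map on $L_u$. Failure is thus a closed condition of bounded degree on $L_u\otimes\overline\F_p$. We check that it does not hold everywhere. Choose coordinates over $\Z_p$ with $u=(1,0,\dots,0)$ and $C=\operatorname{diag}(q,1,\dots,1)$, and take $qB_{11}=1$. Modulo $p$ the pencil has determinant $-y\det(xA'-yB')$, where $A'$ and $B'$ are obtained by deleting the first row and column. As $A'$ has corank at most $1$, we can diagonalize it and choose $B'$ so that $\det(xA'-B')$ is nonzero with simple roots. The remaining member $AC$ has corank $1$, so the criterion holds. Failure at $p$ therefore occurs for a proportion $O(1/p+q^{-\vartheta})$ of the box.

The total number of failures is
\[
\ll\sum_{q\le X}\frac{q^{N+1}}{\varphi(q)}\Big(\frac1M+\sum_{p\mid q,\ p>M}\frac1p+q^{-\vartheta/2}\Big)\ll\frac{X^{N+1}}M+o(X^{N+1}).
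\]

\emph{Step 3: reducible pairs.} If $g$ is reducible over $\Q$, it is reducible modulo every $p$. If the class is reducible, then $\delta_p\in\Q_p^\times K_g^{\times2}$ for every $p$. When $\bar g$ has $N$ distinct rational roots, this allows at most $2$ of the $2^{N-1}$ classes of a given norm. By \eqref{beta}, imposing either local condition at a large prime multiplies $\beta_p$ by a factor at most some constant less than $1$. Step~1, applied with these conditions at more and more primes, shows that both kinds of pairs contribute $o(X^{N+1})$. Letting $M\to\infty$ completes the proof.
\end{proof}

\subsubsection{The cusp}
A \emph{majorant} of $A$ is a Euclidean norm on $\R^N$ having an orthonormal basis in which $A$ is diagonal with entries $\pm1$.

\begin{lemma}\label{cusp}
Let $t_1\le\dots\le t_N$ be the successive minima of $\Z^N$ for a majorant of $A$. The number of irreducible projective $B\in\bigcup_{q\le X}Y_q$ for which $T$ has operator norm at most $C_0$ is
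\[
\ll_{C_0}X^{N+1}\,t_1^{2/3}\prod_{i=1}^nt_i^{2i-N}.
\]
\end{lemma}

\begin{proof}
Since $\Z^N$ is isometric to its dual, $t_it_{N+1-i}\asymp1$. In a reduced basis $v_1,\dots,v_N$ we have $A_{ij},B_{ij}\ll t_it_j$. Each coset of $V(\Z)$ contains
\[
\ll\prod_{i\le j}(1+t_it_j)\asymp\prod_{i\le n}t_i^{2i-N-2}
\]
such matrices $B$, and $\prod_{i\le n}t_i^2\ge t_1^{N-2}t_n^2$. It thus suffices to confine the matrices being counted to
\begin{equation}\label{goal}
O\big(X^{N+1}t_1^{N-4/3}t_n^2\big)
\end{equation}
cosets. This is trivial if $t_1\gg1$, so assume that $t_1$ is small.

\emph{Step 1: two nonvanishing conditions.} Identify $\Z^N$ with the lattice $L$ of Proposition~\ref{param}. Let $h_{ij}\in\Q[x]$ be the polynomial of degree less than $N$ with $h_{ij}(\theta)=v_iv_j/\delta$. Its $x^{N-1}$-coefficient is $g_0A_{ij}$, and $h_{11}\ne0$.

Suppose that $t_n$ is small. Then $A_{ij}=0$ for $i,j\le n$, so we may regard these $h_{ij}$ as binary forms of degree $2n-2$. We claim that $h_{11}h_{jj}\ne h_{1j}^2$ for some $j\le n$. If not, write $h_{11}=\ell h^2$ with $\ell$ squarefree. Then $\ell h$ divides the $n$ independent forms $h_{11},\dots,h_{1n}$. The multiples of $\ell h$ of degree $2n-2$ form a space of dimension $n-\frac12\deg\ell$, so $\ell$ is constant. This makes the class reducible, a contradiction.

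For an integer $k\ge C_0+1$, replace $T$ by $(k-T)^{-1}$. This operation is injective and gives an operator of norm at most $1$. It replaces $g$ by a $\GL_2(\Z)$-equivalent form with leading coefficient $g(k,1)$, so it preserves projectivity. By partial fractions, the new matrix $B$ has entries $h_{ij}(k)/g(k,1)$. We may choose $k$ among $3N$ consecutive values to avoid the roots of the relevant polynomials. After enlarging $X$ by a constant factor, we may therefore assume that $B_{11}\ne0$ and, if $t_n$ is small, that $B_{11}B_{jj}\ne B_{1j}^2$ for a fixed $j\le n$.

\emph{Step 2: the first row.} Choose $\lambda\in(\Z/q)^\times$ and $u\in(\Z/q)^N$ at random. Let $P_q$ be the probability that $\lambda uu^t/q+V(\Z)$ contains a matrix satisfying our size and nonvanishing conditions. The number of cosets to be counted is $\ll X^N\sum_{q\le X}P_q$.

Given $u_1$, the number $\lambda u_1^2/q$ is uniform modulo $1$ among the reduced fractions with some denominator dividing $q$. The probability that it is congruent to a nonzero number of size $O(t_1^2)$ is thus $\ll t_1^2q/\varphi(q)$. When this happens, $\lambda u_1/q$ has denominator $\gg t_1^{-2}$. Conditional on $\lambda$ and $u_1$, the entries $\lambda u_1u_l/q$ with $l>1$ are then independent, and each lies within $O(t_1t_l)$ of an integer with probability $O(t_1t_l)$. Since $\prod_lt_l\asymp1$, we obtain
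\begin{equation}\label{first}
\sum_{q\le X}P_q\ll Xt_1^N.
\end{equation}
This gives \eqref{goal} unless $t_n$ is small, which we now assume.

\emph{Step 3: a $2\times2$ minor.} The block of $B$ with indices $1,j$ has entries at most $\tau\asymp t_n^2$. Condition on $w=\gcd(u_1,u_j,q)$, which takes a given value with probability at most $w^{-2}$, and put $q'=q/\gcd(q,w^2)$. Modulo integers, the block is uniform among the $\asymp q'^2$ classes $\lambda'u'u'^t/q'$ with $\lambda'$ a unit and $u'\in(\Z/q')^2$ primitive. So the block satisfies our conditions with probability $\ll n(q')/q'^2$, where $n(q')$ counts the integer solutions of
\[
ad-b^2=q'k,\qquad |a|,|b|,|d|\le q'\tau,\qquad ak\ne0.
\]

We claim that $\sum_{q'\le Y}n(q')\ll Y^3\tau^3$. Fix $a$ and $k$, noting that $|k|\le2Y\tau^2$, and put $r=\gcd(a,k)$. Since $r\mid b^2$ and $r\le Y\tau$, there are $O(Y\tau r^{-1/2})$ choices of $b$. Then $d$ is determined modulo $k/r$ and lies in an interval of length at most
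\[
2\min(Y\tau,\,Y|k/a|)\le2Y(\tau|k/a|)^{1/2}.
\]
The last quantity is $\gg|k|$, so there are $O(rY\tau^{1/2}|ak|^{-1/2})$ choices of $d$, each determining $q'$. Finally $\sum_{a,k}(\gcd(a,k)/|ak|)^{1/2}\ll(Y\tau\cdot Y\tau^2)^{1/2}$, and the claim follows.

Consequently $\sum_{q'\le X}n(q')/q'^2\ll X\tau^3$. The ratio $q/q'$ divides $w^2$, and $\sum_ww^{-2}\#\{s:s\mid w^2\}$ converges. The remaining entries of the first row contribute $\prod_{l\ne1,j}t_1t_l\ll t_1^{N-4}$, as in Step~2. Hence
\begin{equation}\label{second}
\sum_{q\le X}P_q\ll Xt_1^{N-4}t_n^6.
\end{equation}
The geometric mean of \eqref{first} and \eqref{second}, with weights $\frac23$ and $\frac13$, gives \eqref{goal}.
\end{proof}

\subsubsection{Proof of Theorem~\ref{irr} for even $N$}
Let $\Phi$ be the indicator function of the $B\in V(\R)$ with $P\in\mathcal P$ and sign vector in $\Sigma$. If $A=\Tr(\alpha vw)$, then $\sum_\sigma|\sigma\alpha||\sigma v|^2$ defines a majorant for which the norm of $T$ is its spectral radius. As $G(\R)$ is transitive on majorants, a fixed ball meets every orbit on which $\Phi=1$. Choose a continuous compactly supported $\psi_0\ge0$ equal to $1$ on a neighbourhood of this ball. Put $\psi(B)=\psi_0(B)/\int_{G(\R)}\psi_0(\gamma B)\,d\gamma$ where $\Phi(B)=1$, and $\psi(B)=0$ elsewhere. Then $\psi$ is bounded, compactly supported and continuous almost everywhere. Unfolding, as in the averaging method of \cite{Bh,BS}, gives
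\begin{equation}\label{unfold}
\sum_{B\bmod G(\Z)}\frac{\phi(B)\Phi(B)}{\#\mathrm{Stab}(B)}=\int_{G(\Z)\backslash G(\R)}\sum_B\phi(B)\psi(\gamma^{-1}B)\,d\gamma,
\end{equation}
where $B$ runs over the irreducible projective elements of $\bigcup_{q\le X}Y_q$.

Fix a majorant $|\cdot|$, and apply Lemma~\ref{cusp} to the majorant $v\mapsto|\gamma^{-1}v|$. By reduction theory \cite{Bo}, the set of $\gamma$ for which $t_1,\dots,t_n$ lie in given dyadic intervals has volume $\ll\prod_{i\le n}t_i^{N-2i}$. This product is the modulus character of a minimal rational parabolic subgroup, since $t_i\asymp1$ when $i\le n$ exceeds the Witt index. The sum of $t_1^{2/3}$ over dyadic $t_1\le\dots\le t_n\ll1$ converges. So the integrand in \eqref{unfold}, divided by $X^{N+1}$, is dominated by an integrable function independent of $X$. By Lemma~\ref{body}, \eqref{unfold} equals
\begin{equation}\label{oneA}
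\frac{X^{N+1}}{N+1}\Vol(G(\Z)\backslash G(\R))\int\psi\,dB\,\prod_p\beta_p+o(X^{N+1}).
\end{equation}
By \eqref{jac}, $\int\psi\,dB=\Vol(\mathcal P)\cdot2^{-r_1-r_2}\#\Sigma\cdot2\Pr(A_\infty\cong A)$.

Each class of $\cS(R_g)$ gives two $\SL_N(\Z)$-orbits of pairs, each with stabilizer $\{\pm1\}$. By Lemma~\ref{content}, the number of classes we want is thus the sum of \eqref{oneA} over the finitely many $\SL_N(\Z)$-classes of $A$. The Tamagawa number of $\SO(A)$ is $2$ \cite{We}. This means that the sum of $\Vol(G(\Z)\backslash G(\R))\prod_p\Vol(G(\Z_p))$ over the classes in a genus is $2$. By \eqref{beta}, the count per unit volume of the region \eqref{cone} tends to
\[
2^{r_2}\#\Sigma\cdot2\sum_{\mathcal G}2\Pr(A_\infty\cong\mathcal G\otimes\R)\prod_p\int_{g\text{ primitive}}2\Pr_{\delta\in R_{cg}^\times}(A_{g,\delta}\cong\mathcal G\otimes\Z_p)\,dg.
\]
The case $c=1$ is the theorem for primitive forms. Together with the bound $w_p\le4^N$, it shows that the forms of content $c$ and height less than $X$ contribute $O_\varepsilon(c^\varepsilon(X/c)^{N+1})$, uniformly in $c$. We may therefore multiply the last display by $c^{-N-1}$ and sum over $c$. This turns the integral at $p$ into $2\Pr(A_p\cong\mathcal G\otimes\Z_p)$. \qed

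\subsubsection{Proof of Theorem~\ref{irr} for odd $N$}
We need Theorem~\ref{hsv} with local weights. This is implicit in \cite{HSV}, but it can also be deduced from the unweighted statement, as follows.

Replacing $\delta$ by $-\delta$ changes the sign of its norm and preserves each $w_p$, so it is enough to count classes of positive norm. For primitive $g$, these correspond to the projective $\SL_N(\Z)$-orbits on $V(\Z)^2$ with invariant form $g$. Over $\Z_v$ the projective orbits correspond to the classes of square norm in $R_g^\times/R_g^{\times2}$, and the stabilizer is the group of elements of norm $1$ in $R_g^\times[2]$; see \cite{Wo2} and \cite[\S2]{HSV}. By \eqref{herbrand}, the sum of $1/\#\mathrm{Stab}$ over these orbits is $|2|_p^{1-N}$ at $p$, and it is $2^{-r_2}$ at infinity.

Let $\phi\ge0$ be a bounded locally constant function of the sign vector and of $(g,\delta_p)$ at finitely many primes. Let $\E\phi$ be its mean over primitive $g$ and classes of square norm. Unfold the weighted count as in \eqref{unfold}, now with $G=\SL_N$. For fixed $\gamma$, the inner sum runs over the lattice points of a homogeneously expanding region. By the argument of Lemma~\ref{projective}, a pair is projective at a large prime unless its reduction lies on a fixed subscheme of codimension at least $2$. Ekedahl's sieve \cite{Ek} thus evaluates the inner sum as a product of local densities, and reducible pairs are removed as in Step~3 of Lemma~\ref{body}. Now apply Fatou's lemma, the analogue of \eqref{jac}, and the fact that $\SL_N$ has Tamagawa number $1$. The lower limit of the mean weighted number of irreducible classes of positive norm is then at least $2^{N-1-r_2}\E\phi=2^{r_1+r_2-1}\E\phi$.

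For $\phi=1$ this lower bound is the true average, by Theorem~\ref{hsv} and Lemma~\ref{selmer}. Applying the bound to both $\phi$ and $\sup\phi-\phi$ shows that it is the true average for every $\phi$. Since $w_p$ is invariant under $\Z_p^\times$ and $N$ is odd, its mean over classes of square norm equals its mean over all classes, which is $1$ by Lemma~\ref{content}. Total positivity has probability $2^{1-r_1}$. This proves the theorem for forms of each fixed content, and we sum over the content as before. \qed

\section{Evaluation of the local averages}

\subsection{Reduction to a power series ring}
Let $\cO$ be a finite unramified extension of $\Z_p$, and put $z=1/\#(\cO/p)$. Let $\Lambda=\cO[[x]]$, with maximal ideal $\mathfrak m$. For $h\in\Lambda$, let $\ord h$ be the order of vanishing of $\bar h$. The set $\Lambda_m=\{h:\ord h=m\}$ has measure $(1-z)z^m$. For $h\in\Lambda_m$, write $R_h=\Lambda/(h)$ and $K_h=R_h[1/p]$. If $h$ is random in a residue class of $\Lambda_m$ modulo $p$, its Weierstrass polynomial is uniform among the monic lifts of $x^m$. The \emph{series} of a quantity depending on the ideal $(h)$ is the power series in $t$ whose $t^m$-coefficient is its mean over $\Lambda_m$.

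The completed local ring of $\PP^1_{\Z_p}$ at a closed point $P$ is such a ring $\Lambda$, with $z=p^{-\deg P}$. If $g$ is a random lift of a nonzero form with divisor $\sum m_PP$, then $R_g=\prod_PR_{h_P}$. By Hensel's lemma the ideals $(h_P)$ are independent, and each is distributed as for a random element of $\Lambda_{m_P}$. There are $\pi_N$ effective divisors of degree $N$. Hence a product of local quantities with series $F_P(t)$ has mean
\begin{equation}\label{euler}
\pi_N^{-1}\cdot[t^N]\prod_PF_P(t^{\deg P})
\end{equation}
over primitive $g$. We write $Z(t)=\prod_P(1-t^{\deg P})^{-1}=1/((1-t)(1-pt))$.

For $b=(b_1,b_2)\in\Lambda^2$ put $\|b\|=1/[\Lambda:(b_1,b_2)]$. This is the normalized absolute value of the resultant when $b_1$ is a Weierstrass polynomial and $b_2$ is a polynomial. The mean of $\|b\|$ over a residue class modulo $p$ depends only on $a=\min(\ord b_1,\ord b_2)$, because $\GL_2(\Lambda)$ moves the class to that of $(x^a,0)$. Call this mean $e_a$, so that $e_0=1$, and put $E(T)=E_P(T)=\sum_ae_aT^a$.

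\begin{lemma}\label{resultant}
We have $(1-zT)E(T)=(1-z^2T)E(z^2T)$ and $\prod_PE_P(T^{\deg P})=1/(1-T)$.
\end{lemma}

\begin{proof}
For $b_1\in\Lambda_a$ we have $\|(b_1,pb_2)\|=z^a\|(b_1,b_2)\|$. Sorting by $\ord b_2$ gives
\[
z^{-a}e_a=(1-z)\sum_{j<a}z^je_j+z^ae_a.
\]
Subtracting consecutive equations yields $(1-z^{2a+2})e_{a+1}=z(1-z^{2a+1})e_a$, which is the first identity. The product $\mathcal E(T)$ over all $P$ therefore satisfies $\mathcal E(T)/Z(T/p)=\mathcal E(T/p^2)/Z(T/p^2)$. This says that $(1-T)\mathcal E(T)$ is invariant under $T\mapsto T/p^2$, so it is constant.
\end{proof}

\subsection{Counting square roots}
Let $\mu$ be the Haar measure on $K_h$ with $\mu(R_h)=1$. The next lemma holds for all $p$, including $2$.

\begin{lemma}\label{conductor}
Let $\mathcal D\subset\Lambda$ be compact and open, and let $m\ge1$. For $2a+l=m$, choose $s,w\in\Lambda$ and $v\in\Lambda_l$ at random. Suppose that
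\[
P_{a,l}=\Pr\big(s^2-vw\in\mathcal D+(vb_1^2+2sb_1b_2+wb_2^2)\Lambda\big)
\]
is the same for all $b_1\in\Lambda_a$ and $b_2\in p\Lambda$. If $\mathcal D_h$ denotes the image of $\mathcal D$ in $R_h$, then
\[
\E_{h\in\Lambda_m}\,\mu\{u\in K_h:u^2\in\mathcal D_h\}=\sum_{2a+l=m}e_aP_{a,l}.
\]
\end{lemma}

\begin{proof}
We sort the elements $u$ by their conductor $J=\{\lambda\in\Lambda:\lambda u\in R_h\}$, an ideal of finite index. Those with $J=\Lambda$ contribute $P_{0,m}$.

Suppose $u^2\in R_h$ and $J\ne\Lambda$. The $\Lambda$-module $R_h+R_hu$ has depth $1$, so the kernel of $\Lambda^2\to R_h+R_hu$, $(c,b)\mapsto bu-c$, is free of rank $2$. Let $(c_i,b_i)$ for $i=1,2$ be a basis. Then $J=(b_1,b_2)$, and $c_i\in J$ because $c_iu=b_iu^2$. The determinant $c_1b_2-c_2b_1$ generates $(h)$, since $R_h+R_hu$ agrees with $R_h$ away from $\mathfrak m$.

Conversely, fix a proper ideal $J=(b_1,b_2)$ of finite index $\nu$. We may choose the generators with $b_1\in\Lambda_a$ and $b_2\in p\Lambda$, where $a=a(J)\ge1$. They form a regular sequence, so $J^2$ has index $\nu^3$. For a matrix $\tau\in M_2(\Lambda)$ put $h=\det(\tau b,b)$. When $\bar h\ne0$, there is a unique $u\in K_h$ with $ub=\tau b$, and
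\[
u^2-\operatorname{tr}(\tau)u+\det\tau=0.
\]
The conductor of $u$ is exactly $J$. Indeed, it contains $J$; and if $\lambda\tau b-\lambda'b=hy$ with $y\in\Lambda^2$, taking the determinant with $b$ gives $\lambda=\det(y,b)\in J$.

The homomorphism $\tau\mapsto h$ has image $J^2$ and kernel $\{\tau:\tau b\in\Lambda b\}$. So for random $\tau$, the element $h$ is uniform in $J^2$, and given $h$, the element $u$ is uniform in one coset $u_h+R_h$. For a unit $\lambda$ we may take $u_{\lambda h}=\lambda u_h$. By the second paragraph, an element with conductor $J$ and square in $R_h$ exists only if $h\in J^2$, and it lies in exactly one of the cosets $\lambda u_h+R_h$ with $\lambda\in(\Lambda/J)^\times$. These $(1-z)\nu$ cosets contribute equally after integration over $h$.

Next, $u^2\in R_h$ if and only if $\operatorname{tr}\tau\in J$, which has probability $1/\nu$. The matrices that annihilate $b$ have traces filling $J$. Hence $\tau b$ has the same distribution given $\operatorname{tr}\tau\in J$ as it has for a random matrix $\tau=\left(\begin{smallmatrix}s&w\\-v&-s\end{smallmatrix}\right)$ of trace zero. For this matrix,
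\[
h=vb_1^2+2sb_1b_2+wb_2^2,\qquad u^2=s^2-vw,\qquad\ord h=2a+\ord v.
\]
The contribution of $J$ to the mean over $\Lambda_m$ is therefore $(1-z)\nu^{-3}z^{-2a}P_{a,m-2a}$, or $0$ if $2a>m$.

Finally, the pairs generating $J$ have measure $(1-z)(1-z^2)\nu^{-2}$, and the pairs with $\min(\ord b_1,\ord b_2)=a$ have measure $(1-z^2)z^{2a}$. Thus $\sum_{a(J)=a}(1-z)\nu^{-3}z^{-2a}=e_a$, where $J$ runs over the ideals of finite index with two generators.
\end{proof}

\begin{lemma}\label{series}
The following quantities have the indicated series.
\begin{itemize}
\item[(a)] The number of cosets $uR_h^\times$ with $u^2\in R_h^\times$ has series $E(t^2)/(1-t)$.
\item[(b)] For $p=2$, the number of cosets $u(1+2R_h)$ with $u^2\in1+2R_h$ has series $E(t^2)(1+t)/(1-t^2/z)$.
\item[(c)] For $p=2$ and $\xi\in\Lambda^\times$, the number of cosets $u(1+2R_h)$ with $u^2\in2\xi+4R_h$ has series $E(t^2/z)$.
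\item[(d)] For nonzero $\xi\in\cO$, the number of square roots of $\xi$ in $K_h$ has series $E(t^2)(1+t)/(1-t)$ if $\xi$ is a square. The series is $E(t^2)$ if $\sqrt\xi$ generates the unramified quadratic extension, and $E(z^{j-2}t^2)$ if it generates a ramified extension with discriminant $(p^j)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $\mathcal D=\Lambda^\times$ we have $P_{a,l}=1-z$, which is also the measure of each coset.

(b) For $\mathcal D=1+2\Lambda$ the condition is $(s+1)^2\equiv vw$ modulo $(2,vb_1^2)$. It requires $\ord(s+1)\ge l/2$, and it then determines $w$ modulo $(2,x^{2a})$. So $P_{a,l}=z^{\lceil l/2\rceil+2a}$. Dividing by the measure $z^m$ of a coset leaves $z^{-\lfloor l/2\rfloor}$.

(c) For $\mathcal D=2\xi+4\Lambda$ the condition is $s^2-2\xi\equiv vw$ modulo $(4,vb_1^2)$. It requires $s^2-2\xi\in(4,v)$, and it then holds for a proportion $z^{4a}$ of the $w$. The requirement is vacuous if $l=0$. If $l>0$, it forces $s\in\mathfrak m$, so that $s^2-2\xi\notin\mathfrak m^2$, and it says that $v$ is a unit multiple of $s^2-2\xi$ modulo $4$. Thus $l=2\ord s$, and the Weierstrass polynomial of $v$ is prescribed modulo $4$. For even $l>0$ this has probability $(1-z)z^{l/2}z^l$. Each coset has measure $z^{3m/2}$, so the series is $E(zt^2)(1-zt^2)/(1-t^2)$. This equals $E(t^2/z)$ by Lemma~\ref{resultant}.

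(d) Take $h$ to be a separable Weierstrass polynomial. If $\xi$ is a square, we are counting ordered monic factorizations $h=h_1h_2$. The Jacobian of multiplication is $\pm\Res(h_1,h_2)$, so the mean is $\sum_{a+a'=m}e_{\min(a,a')}$.

Otherwise, let $\cO[\omega]$ be the ring of integers of the extension, with $\omega$ a uniformizer in the ramified case. We are counting monic polynomials $b_1+\omega b_2$ with norm $h$, so $m=2a$. The Jacobian of $(b_1,b_2)\mapsto h$ is $\pm(\omega-\omega')^{2a}\Res(b_1,b_2)$, where $\omega'$ is the conjugate of $\omega$. Here $b_1$ is a Weierstrass polynomial of degree $a$, and $\deg b_2<a$. In the unramified case $p\mid b_2$, the two parameter spaces have equal measure, and the mean is $e_a$. In the ramified case $b_2$ is unrestricted. The ratio of measures is then $z^{-a}$ and the mean of $\|b\|$ is $z^{-a}e_a$, giving $z^{(j-2)a}e_a$.
\end{proof}

Let $\eta=1$ if $N$ is even and $\eta=0$ if $N$ is odd.

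\begin{prop}\label{iota}
Over all $f\in U_N(\Z_p)$, the means of $\iota_p^0$ and $\iota_p^1$ are $1+s_p-\eta s_p/\pi_N$ and $\eta p^n/\pi_N$. Over primitive $f$ they are $\alpha_0/\pi_N$ and $\eta p^n/\pi_N$.
\end{prop}

\begin{proof}
Write $f=p^kg$ with $g$ primitive, and condition on $k$. For $k\ge1$ we have $R_f^\times=\Z_p^\times(1+p^kR_g)$. We use \eqref{roots}, \eqref{euler} and Lemma~\ref{resultant} throughout, and letters refer to Lemma~\ref{series}.

Consider $\iota_p^1$. If $p=2$ and $k\le1$, the local series is $E(t^2/z)$ by (c), after averaging over $\xi$ when $k=0$. In all other cases, the element $p\delta$ of \eqref{roots} is in each local factor a square times a uniformizer of $\cO$. Then (d) applies with $p^j=|4p|_p^{-1}$, and the factor $|2|_p^{-N}$ again makes the series $E(t^2/z)$. The product over $P$ is $1/(1-pt^2)$, so the mean is $\eta p^n/\pi_N$ for every $k$.

Let $\alpha_k/\pi_N$ be the conditional mean of $\iota_p^0$. By (a),
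\[
\alpha_0=[t^N]\frac{Z(t)}{1-t^2}=\sum_{j=0}^n\pi_{N-2j},
\]
in agreement with our earlier notation. For $\xi\in\Z_p^\times$, the products over $P$ of the series in (d) are
\[
Z(t)^2(1-pt^2),\qquad\frac{1-pt^2}{(1-t^2)(1-p^2t^2)},\qquad\frac1{1-t^2}
\]
when $\xi$ is respectively a square, an unramified nonsquare, or (for $p=2$) congruent to $3$ modulo $4$. In the second case $\xi$ becomes a square at the points of even degree, and we use $\prod_{2\mid\deg P}\frac{1+t^{\deg P}}{1-t^{\deg P}}=\frac{1-pt^2}{1-p^2t^2}$. This follows by comparing the zeta functions of $\PP^1$ over $\F_p$ and $\F_{p^2}$. With $\sigma=p+p^3+\dots+p^{2n-1}$, the three $t^N$-coefficients are $(N+1)\pi_N$, $\eta(\pi_N-2\sigma)$ and $\eta$.

For odd $p$ and $k\ge1$, it follows that $\alpha_k$ is the mean of the first two coefficients, namely
\[
\alpha_*=(n+1)\pi_N-\eta\sigma.
\]
We claim that for $p=2$ the weighted mean of the $\alpha_k$ with $k\ge1$ is also $\alpha_*$. Put $\epsilon=p^{-N-1}$ and $\varpi=\sum_{j=0}^n4^j$. By (b),
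\[
\alpha_1=[t^N]\frac{Z(t)}{1-4t^2}=\frac{n+1}\epsilon-\varpi.
\]
Independently in each local factor, a random element of $1+4R_g$ is equally likely to be a square or a square times the unramified nonsquare of $\cO$. The mean of the first two series in (d) is the series in (a). Since $\Z_2^\times=\pm(1+4\Z_2)$ and $1+8R_g$ consists of squares, we get
\[
\alpha_2=2^{N-1}(\alpha_0+\eta),\qquad\alpha_k=2^{N-1}(\alpha_*+\eta)\quad(k\ge3).
\]
Using $1-\epsilon=\epsilon\pi_N$ and $\alpha_0=(4-2\eta)\varpi-(n+1)$, we find that the weighted mean is
\[
\epsilon\pi_N\alpha_1+\epsilon^2\pi_N\alpha_2+\epsilon^2\alpha_3=(n+1)\pi_N+\tfrac14\eta\epsilon\,(\pi_N+1-\sigma-2\varpi\pi_N).
\]
For even $N$ we have $\varpi=2\sigma+1$, $\pi_N=3\sigma+1$ and $1/\epsilon=3\sigma+2$, so the last term is $-\sigma$. This proves the claim.

For every $p$, the mean of $\iota_p^0$ is thus $((1-\epsilon)\alpha_0+\epsilon\alpha_*)/\pi_N$. It remains to note that $(1-\epsilon)\alpha_0/\pi_N=1+s_p-(n+1)\epsilon$, and that $\epsilon\sigma=s_p$ for even $N$.
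\end{proof}

\subsection{The distribution of the forms $A_p$}
Let $N=2n$. Let $\rho_p$ be the probability that $\bar f$ is a constant multiple of a square. Thus $\rho_p=p^{-n}$ in the family of all forms, and $\rho_p=\pi_n/\pi_N$ in the family of primitive forms. For a unimodular form $A$ over $\Z_2$, the \emph{oddity} is $o(A)=A(w,w)\bmod8$, where $w$ is any vector with $A(w,x)\equiv A(x,x)\pmod2$ for all $x$.

\begin{prop}\label{forms}
Let $d=\pm1$. In either family, $2\Pr(d(A_p)=d)=1+(\frac dp)\rho_p$ for odd $p$, and
\begin{align*}
4\Pr(d(A_2)=d)&=1+d\,2^{-n}\rho_2+(1+d)4^{-n}\rho_2,\\
4\,\E\big[1_{d(A_2)=1}\,\ee(-o(A_2)/8)\big]&=2^{1-n}(1+\rho_2).
\end{align*}
\end{prop}

\begin{proof}
For odd $p$, every unit of $R_f$ has square norm if $k\ge1$ or if all $m_P$ are even. Otherwise the norm is equidistributed modulo squares. This gives the first formula. Now let $p=2$ and $A=A_2$.

\emph{The case $k\le1$.} Condition on $\bar g$ and on $\bar\delta\in R_g/2R_g$. Separate the point at infinity from the other points in the support of $\bar g$, and use the coordinate $1/x$ there. This expresses $A$ as an orthogonal sum of at most two forms $\Tr(\delta'vw/h')$ on rings $\Z_2[x]/(h)$ with $h$ monic. The pairs $(h,\delta')$ are independent and uniform in fixed classes modulo $2$. The Gram matrix in the power basis is the Hankel matrix $(y_{i+j})$, where $\delta'/h=\sum_{i\ge0}y_ix^{-i-1}$. The map $(h,\delta')\mapsto(y_0,\dots,y_{2\deg h-1})$ is an isomorphism of $\Z_2$-schemes onto the locus where this matrix is invertible, since one recovers $h$ by solving the linear recurrence. Hence $A$ is uniform in a coset of $2\mathcal H$, where $\mathcal H$ is the module of block diagonal matrices with Hankel blocks. Every linear form on $\F_2^N$ is $x\mapsto F(x,x)$ for some $F\in\mathcal H$.

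Suppose $\bar A$ is not alternating. Choose a basis in which $A=1+2F$. Gaussian elimination gives a diagonal form with entries $a_i\equiv1+2F_{ii}+4\sum_{j<i}F_{ij}\pmod8$. The linear map $F\mapsto(F_{ii}+2\sum_{j<i}F_{ij})_i$ on $\mathcal H$ is onto modulo $2$, hence modulo $4$. So the $a_i$ are independent and uniform in $(\Z/8)^\times$, and $o(A)=\sum a_i$. For the four characters $\chi$ modulo $8$, the mean of $\chi(a)\ee(-a/8)$ is $2^{-1/2}$ if $\chi=(\frac2\cdot)$, is $-i2^{-1/2}$ if $\chi=(\frac{-2}\cdot)$, and is $0$ otherwise. Expanding $1_{d(A)=1}$ in characters, we obtain
\begin{equation}\label{typeI}
\Pr(d(A)=d)=\tfrac14,\qquad\E\big[1_{d(A)=1}\ee(-o(A)/8)\big]=2^{-1-n}.
\end{equation}

Suppose $\bar A$ is alternating. Then $o(A)=0$, and $\frac12A(x,x)\bmod2$ is uniform among the quadratic refinements of $\bar A$. We have $d(A)=1$ or $5$ according as the Arf invariant is $0$ or $1$. So
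\begin{equation}\label{typeII}
\Pr(d(A)=-1)=0,\qquad\Pr(d(A)=1)=\E\big[1_{d(A)=1}\ee(-o(A)/8)\big]=\tfrac12(1+2^{-n}).
\end{equation}

On each local factor, $\bar A(v,w)$ is the trace of the residue of $vw\,\omega$, for a differential $\omega$ with a pole of order exactly $m_P$. It is alternating exactly when the polar part of $\omega$ has no terms of odd order. This requires every $m_P$ to be even, that is, $\bar g$ to be a square. If so, it has probability $2^{-n}$ when $k=0$. It always holds when $k=1$, because then $\bar\delta=1$.

\emph{The case $k\ge2$.} We show that \eqref{typeII} holds conditional on $k\ge2$. Write $\delta=\lambda(1+2^kr)$ with $\lambda\in\Z_2^\times$ and $r\in R_g$. Then $d(A)\equiv1+2^k\Tr r\pmod8$. The trace vanishes on $R_g/2R_g$ exactly when $\bar g$ is a square. Thus $d(A)=1$ whenever $f/4$ is a square (possibly zero) modulo $2$, an event of probability $2^{-n}$. Otherwise $d(A)$ is uniform in $\{1,5\}$. The descriptions above, by diagonalization and by the Arf invariant, show that $o(A)-d(A)\bmod8$ depends only on $A\bmod4$. Modulo $4$ the form $A$ agrees with $\lambda A_{g,1}$, which has an isotropic subspace of dimension $n$ and so has $o=0$ and $d=1$. Hence $d(A)=1$ implies $o(A)=0$, as required.

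In the primitive family, \eqref{typeII} applies with probability $2^{-n}\rho_2$. In the family of all forms, with $\epsilon=2^{-N-1}$, it applies with probability $(2^{-n}-\epsilon)(2^{-n}+\epsilon)+\epsilon^2$, which is again $2^{-n}\rho_2$. In all remaining cases \eqref{typeI} applies, and the formulas follow.
\end{proof}

\subsection{Proofs of Theorems~\ref{main}--\ref{primitive}}
Since $\#\mathcal I(R_f)[2]=\prod_p\iota_p^0(f)$ and $\prod_p(1+s_p)=\zeta(2)/\zeta(2n+2)$, Theorem~\ref{ideals} follows from Propositions~\ref{red} and~\ref{iota}. By the same propositions, the average of $\prod_p(\iota_p^0+\iota_p^1)$ is $\kappa$, where $\kappa=\zeta(2)/\zeta(N+1)$ for odd $N$ and $\kappa=\kappa_N$ for even $N$. For primitive forms, $\kappa=\prod_p((\alpha_0+\eta p^n)/\pi_N)$.

The forms for which $K_f$ has a quadratic subfield have density zero, by Hilbert's irreducibility theorem. Lemma~\ref{selmer} and Theorem~\ref{irr} therefore show that the average of $\#\Cl(R_f)[2]$ is $\Theta+2^{1-r_1-r_2}\kappa$, with $\Sigma=\{\pm1\}^{r_1}$. For $r_1>0$, the average of $\#\Cl^+(R_f)[2]$ is $\Theta+2^{-r_2}\kappa$, with $\Sigma$ trivial. This settles odd $N$.

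Let $N$ be even. A unimodular form of rank $N$ over $\Z_p$, with $p$ odd, is determined by $d(A)$. Local unimodular forms come from a genus exactly when they have a common value $d(A_v)=d\in\{\pm1\}$ and $o(A_2)\equiv\sig A_\infty\pmod8$, where $\sig$ is the signature \cite[Chapter 15, \S7]{CS}. Given the first condition, both sides of this congruence are $d-1$ modulo $4$. So its indicator function is $\frac12(1+\ee((\sig A_\infty-o(A_2))/8))$. By Proposition~\ref{forms}, $\Theta=\Theta_1+\Theta_2$, where
\begin{align*}
\Theta_1&=\sum_{d=\pm1}\Pr(d(A_\infty)=d)\big(1+d\,2^{-n}\rho_2+(1+d)4^{-n}\rho_2\big)\prod_{p>2}\Big(1+\Big(\frac dp\Big)\rho_p\Big),\\
\Theta_2&=\sum_{d=\pm1}\E\big[1_{d(A_\infty)=d}\,\ee(\sig A_\infty/8)\big]\cdot4\,\E\big[1_{d(A_2)=d}\,\ee(-o(A_2)/8)\big]\prod_{p>2}\Big(1+\Big(\frac dp\Big)\rho_p\Big).
\end{align*}

Factoring a fundamental discriminant into prime discriminants shows that the Euler product in $\Theta_1$ is $\sum_D|D|^{-n}\prod_{p\mid D}p^n\rho_p$ when $d=1$, with $D$ of both signs. When $d=-1$, it is the same sum weighted by the sign of $D$. If $\Sigma$ is trivial, then $d(A_\infty)=1$ and $\sig A_\infty=0$. Otherwise $d(A_\infty)$ is uniform, and only the positive $D$ survive.

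When $\Sigma=\{\pm1\}^{r_1}$, the signature of $A_\infty$ is a sum of $r_1$ independent signs, and $d(A_\infty)=1$ exactly when $4$ divides it. The archimedean factor in $\Theta_2$ is then $0$ for $d=-1$, by symmetry, and $\cos(\pi/4)^{r_1}=2^{-r_1/2}$ for $d=1$. Hence
\[
\Theta_2=2^{1-r_1-r_2}\prod_p(1+\rho_p).
\]
When $\Sigma$ is trivial, we get instead $\Theta_2=2^{1-n}\prod_p(1+\rho_p)$. Taking $\rho_p=p^{-n}$, so that $\prod_p(1+\rho_p)=\zeta(n)/\zeta(N)$, gives Theorems~\ref{main} and~\ref{narrow}. Taking $\rho_p=\pi_n/\pi_N$ gives Theorem~\ref{primitive}. \qed

\end{document}
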